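\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cp}{cap}

\begin{document}

\title{Opening prescribed gaps in the support of a measure by uniformly small changes of its Verblunsky coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A measure supported on a closed subset $E$ of the unit circle can have small Verblunsky coefficients only if the logarithmic capacity of $E$ is close to $1$. We prove a converse that holds around every measure. Any sequence of Verblunsky coefficients can be changed by at most $C(1-\cp E)^{\gamma}$, uniformly in $n$, so that the new measure is supported on $E$. The constants $C,\gamma>0$ are absolute, and nothing is assumed about the structure of the sequence or the geometry of $E$.

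We also show that every closed set of positive capacity is the exact support of a measure with prescribed moduli $|\alpha_n|$, provided that $1-|\alpha_n|^2$ stays below an explicit constant times a power of the capacity. Examples illustrate the results and give a limit on that power.
\end{abstract}

\section{Introduction}

Let $\mu$ be a nontrivial probability measure on the unit circle $\T$, that is, one with infinite support. Its monic orthogonal polynomials satisfy
\[
\Phi_{n+1}(z)=z\Phi_n(z)-\overline{\alpha}_n\Phi_n^*(z),\qquad \Phi_n^*(z)=z^n\overline{\Phi_n(1/\bar z)}.
\]
The Verblunsky coefficients $\alpha_n=\alpha_n(\mu)$ lie in the open unit disk $\D$, and each sequence in $\D$ comes from exactly one such measure \cite{Simon}. We write
\[
\varphi_n=\Phi_n/\|\Phi_n\|,\qquad \rho_n=\sqrt{1-|\alpha_n|^2}=\|\Phi_{n+1}\|/\|\Phi_n\| .
\]

A basic problem is to understand what the coefficients say about $\supp\mu$. Mart\'{\i}nez-Finkelshtein, Sri Ranga and Veronese \cite{MRV} studied it for a single gap. Using para-orthogonal polynomials and chain sequences, they obtained a criterion for a given arc to miss the support, together with explicit bounds for such an arc. Here we consider all gaps at once, and ask how far the coefficients must be moved to create an arbitrary prescribed family of gaps.

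\begin{definition}
For an infinite closed set $E\subseteq\T$ let
\[
\mathcal D(E)=\sup_{\mu_0}\ \inf_{\supp\mu\subseteq E}\ \sup_{n\ge0}|\alpha_n(\mu)-\alpha_n(\mu_0)|,
\]
where $\mu_0$ and $\mu$ are nontrivial probability measures on $\T$.
\end{definition}

There is a classical obstruction. Comparing $\Phi_n$ with the Chebyshev polynomial of $E$ gives
\begin{equation}\label{classical}
\supp\mu\subseteq E\quad\Longrightarrow\quad \limsup_{n\to\infty}(\rho_0\cdots\rho_{n-1})^{1/n}\le\cp E ,
\end{equation}
where $\cp$ is the logarithmic capacity; see \cite{SimonCap,ST}. Its role as a limit on how thin a spectrum can be is discussed in \cite[Section 9]{DF}.

The results that we know in the opposite direction need special coefficients. Limit-periodic sequences with very thin spectra were constructed by Avila \cite{Avila} and, on the circle, in \cite{EFGL,FO}. There the thin set is produced by the construction and is not chosen in advance. Damanik and Li \cite{DL} open gaps for coefficients generated by strictly ergodic systems. Craig \cite{Craig} and P\"oschel \cite{Poschel} prescribe the eigenvalues of discrete Schr\"odinger operators, at large coupling and under small divisor conditions.

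Our main result is that capacity is the only obstruction, whatever the initial measure.

\begin{theo}\label{main}
There are absolute constants $C,\gamma>0$ such that for every infinite closed set $E\subseteq\T$,
\[
\sqrt{1-(\cp E)^2}\ \le\ \mathcal D(E)\ \le\ C\,(1-\cp E)^{\gamma}.
\]
In particular, $\mathcal D(E_k)\to0$ if and only if $\cp E_k\to1$.
\end{theo}

The lower bound is \eqref{classical} with $\alpha_n(\mu_0)\equiv0$. The upper bound appears to be new even for this $\mu_0$. It applies to sets whose gaps are dense, and to sets of Hausdorff dimension zero.

The second result concerns sets whose capacity may be small.

\begin{theo}\label{moduli}
Let $\kappa=(3+\sqrt5)/2$, let $E\subseteq\T$ be closed with $\cp E>0$, and let
\[
0<\varrho_n\le\tfrac1{30}(\cp E)^{\kappa},\qquad n\ge0 .
\]
Then there is a probability measure with $\supp\mu=E$ and $\rho_n(\mu)=\varrho_n$ for all $n$. Hence, by \eqref{classical}, the supports of measures with $\sup_n|\alpha_n|<1$ are exactly the closed sets of positive capacity.
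\end{theo}

\begin{remark}
We do not determine the best exponents. Our $\gamma$ is very small, and the lower bound only shows that $\gamma\le1/2$. Example 3 shows that $\kappa$ cannot be replaced by a number below $2$.
\end{remark}

The paper is arranged as follows. Section \ref{prelim} lists the standard facts we use. In Section \ref{local} we show that every sequence of coefficients is uniformly close to that of a pure point measure with strong localization properties. Section \ref{moving} shows that the mass points of such a measure can be moved with little effect on the coefficients. In Section \ref{placing} we move them into $E$ and prove Theorem \ref{main}. Theorem \ref{moduli} is proved in Section \ref{small}, and Section \ref{examples} contains examples.

\section{The Szeg\H{o} recurrence and Heine's formula}\label{prelim}

Throughout, $\sigma$ is normalized arc length on $\T$ and $C$ denotes absolute constants. The facts about orthogonal polynomials below can be found in \cite{Simon,SimonCMV}.

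Let $g_\alpha(b)=(b-\bar\alpha)/(1-\alpha b)$. For $z\in\T$ the unimodular numbers $b_n=\varphi_n(z)/\varphi_n^*(z)$ satisfy $b_{n+1}=g_{\alpha_n}(zb_n)$. For $n\ge m$ let $T_{n,m}=T^z_{n,m}$ be the composition of the maps $b\mapsto g_{\alpha_k}(zb)$, $k=m,\dots,n-1$, applied in this order, and let $T_{m,n}=T_{n,m}^{-1}$. Then
\begin{equation}\label{deriv}
|T_{n,m}'(b_m)|=|\varphi_m(z)|^2/|\varphi_n(z)|^2 .
\end{equation}
A M\"obius automorphism $T$ of $\D$ with zero $a$ satisfies
\begin{equation}\label{poisson}
|T'(b)|=(1-|a|^2)/|b-a|^2,\qquad b\in\T .
\end{equation}

For $z\in\T$ we have $\mu(\{z\})=(\sum_n|\varphi_n(z)|^2)^{-1}$. A mass point $z$ is an eigenvalue of the five-diagonal unitary CMV matrix of $\mu$. The $n$th entry of the normalized eigenvector has squared modulus $\mu(\{z\})|\varphi_n(z)|^2$. Suppose that $\alpha_{a-1}$ is replaced by $-1$ (no change is needed if $a=0$) and $\alpha_{a+N-1}$ by $\tau\in\T$. Then the sites $a,\dots,a+N-1$ form a unitary block. Its eigenvalues are the simple zeros of a para-orthogonal polynomial, namely the solutions of
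\begin{equation}\label{para}
z\,T^z_{a+N-1,a}(1)=\bar\tau .
\end{equation}

Finally, let $\mu=\sum_{j\ge0}w_j\delta_{\lambda_j}$ with distinct $\lambda_j$ and $w_j>0$. Let $I$ be a random set of $n$ indices with
\[
\Pb(I)=\Big|\det\big(\sqrt{w_j}\,\varphi_m(\lambda_j)\big)_{m<n,\,j\in I}\Big|^2
\ \propto\ \prod_{j\in I}w_j\prod_{j,k\in I,\ k<j}|\lambda_j-\lambda_k|^2 .
\]
Heine's formula $\Phi_n(z)=\Ex\prod_{j\in I}(z-\lambda_j)$ gives
\begin{equation}\label{heine}
\overline{\alpha}_{n-1}=(-1)^{n-1}\,\Ex\prod_{j\in I}\lambda_j .
\end{equation}
The set $I$ is a determinantal process \cite{HKPV} whose kernel is an orthogonal projection $Q$, with $Q_{jj}=\sum_{m<n}w_j|\varphi_m(\lambda_j)|^2$. By Hadamard's inequality, for every finite set $Y$,
\begin{equation}\label{hadamard}
\Pb(Y\subseteq I)\le\prod_{j\in Y}Q_{jj},\qquad \Pb(Y\cap I=\emptyset)\le\prod_{j\in Y}(1-Q_{jj}).
\end{equation}

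\section{Uniformly localized measures}\label{local}

\begin{theo}\label{ule}
There are absolute constants $C_0\ge1$ and $\eps_0>0$ with the following property. Let $0<\eps\le\eps_0$, $R=\lceil\eps^{-C_0}\rceil$ and $\{\beta_n\}\subset\D$. Then there is a probability measure $\mu=\sum_{j\ge0}w_j\delta_{\lambda_j}$, with distinct $\lambda_j$ and $w_j>0$, such that $|\alpha_n(\mu)-\beta_n|\le3\eps$ for all $n$, and
\begin{align}
w_j|\varphi_n(\lambda_j)|^2&\le e^{R-|n-j|/R}, && n,j\ge0,\label{L}\\
|\lambda_j-\lambda_k|&\ge R^{-51}, && 0<|j-k|\le R^4 .\label{S}
\end{align}
\end{theo}

The three lemmas below adapt known ideas from Anderson localization: a norm bound for an averaged unitary representation \cite{SVW}, the elimination of double resonances \cite{vDK}, and Minami's estimate \cite{Minami}. Uniform localization such as \eqref{L} typically fails for random coefficients \cite{dRJLS}, so we use the Lov\'asz local lemma to select an exceptional realization.

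Let $\eps\le1/4$. In this section $A$ denotes quantities bounded by $\eps^{-C}$, where the absolute constant $C$ may change from line to line but does not depend on $C_0$. At the end we take $C_0$ large and then $\eps_0$ small.

Let the $\alpha_n$ be independent and uniformly distributed on the closed disks with centers $(1-2\eps)\beta_n$ and radius $\eps$. Then $|\alpha_n-\beta_n|\le3\eps$ and $|\alpha_n|\le1-\eps$. For each fixed $b\in\T$,
\begin{equation}\label{density}
|g_{\alpha_n}'(b)|\le A,\quad\text{and the law of $g_{\alpha_n}(b)$ is at most $A\sigma$.}
\end{equation}
For the second statement, note that $g_\alpha(b)=be^{-2i\arg(1-\alpha b)}$, and that $1-\alpha_nb$ is uniform on a disk of radius $\eps$ contained in $\{|w|\le2\}$.

\begin{lemma}\label{gap}
There is $L\in(0,1)$ with $1/L\le A$ such that for all $z\in\T$ and $m,n\ge0$,
\[
\Ex\int|T_{n,m}'|^{1/2}\,d\sigma\le e^{-L|n-m|}.
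\]
\end{lemma}

\begin{proof}
The operators $\pi(g)f=|g'|^{1/2}f\circ g$ are unitary on $L^2(\sigma)$, and the left side equals $\langle\Ex\,\pi(T_{n,m})1,1\rangle$. By independence, and since $\pi(g^{-1})=\pi(g)^*$, it suffices to prove $\|\Ex\,\pi(g_{\alpha_n})\|\le1-1/A$.

Let $\|f\|=1$, $h=\Ex\,\pi(g_{\alpha_n})f$ and $\tau=1-\|h\|^2=\Ex\|\pi(g_{\alpha_n})f-h\|^2$. By \eqref{density}, $|h|\le A$. The set of $\alpha\in\D$ with $\|\pi(g_\alpha)f-h\|^2\le2\tau$ has area at least $\pi\eps^2/2$. Polar coordinates show that it contains two points $\alpha,\alpha'$ on one diameter with $|\alpha-\alpha'|\ge\eps^2/3$. Then $t=g_\alpha^{-1}\circ g_{\alpha'}$ satisfies $\|\pi(t)h-h\|\le3\sqrt\tau$.

The maps $g_\alpha$ and $g_{\alpha'}$ are hyperbolic translations along a common diameter. So the $k$th iterate of $t$ is $g_\xi$ for some $\xi$ with $|\xi|\ge\tanh(k\eps^2/3)$, and
\[
1-\tau-3k\sqrt\tau\le|\langle\pi(g_\xi)h,h\rangle|\le A\int|g_\xi'|^{1/2}d\sigma\le A(1-|\xi|)^{1/4}.
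\]
The right side is at most $1/2$ for some $1\le k\le A$. Hence $\tau\ge1/(64k^2)$.
\end{proof}

For integers $x\ge M\ge1$ let $S(x,M)$ be the set of $z\in\T$ such that
\begin{equation}\label{sing}
|T_{x-M,x}'(b)|^{-1}+|T_{x+M,x}'(b)|^{-1}\le2e^{LM}\quad\text{for some }b\in\T .
\end{equation}
For $0\le x<M$ let $S(x,M)=\{z\in\T:|\varphi_{x+M}(z)|^2\le2e^{LM}|\varphi_x(z)|^2\}$. In both cases $S(x,M)$ is closed and depends only on the $\alpha_k$ with $x-M\le k<x+M$.

\begin{lemma}\label{twobox}
If $|x-y|\ge2M$, then $\Pb\big(S(x,M)\cap S(y,M)\ne\emptyset\big)\le AMe^{-LM/2}$.
\end{lemma}

\begin{proof}
We first fix $z$ and show that
\begin{equation}\label{fixedz}
\Pb(z\in S(x,M))\le Ae^{-LM/2}.
\end{equation}
Let $x\ge M$. Let $a_-$ and $a_+$ be the zeros of $T_{x-M,x}$ and $T_{x+M,x+1}$, put $t_\pm=\sqrt{1-|a_\pm|^2}$, and let $b_-\in\T$ be a nearest point to $a_-$. If $b$ satisfies \eqref{sing}, then \eqref{poisson} and \eqref{density} give $|b-a_-|\le Ae^{LM/2}t_-$ and $|g_{\alpha_x}(zb)-a_+|\le Ae^{LM/2}t_+$. Therefore
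\[
|g_{\alpha_x}(zb_-)-a_+|\le Ae^{LM/2}(t_-+t_+).
\]
For $x<M$ and $z\in S(x,M)$, the same holds with $b_-=b_x$ and $t_-=0$, by \eqref{deriv}. The variable $\alpha_x$ is independent of $(b_-,a_+,t_-,t_+)$. So by \eqref{density} this event has probability at most $Ae^{LM/2}\,\Ex(t_-+t_+)$. By \eqref{poisson} and Lemma \ref{gap}, $\Ex\,t_\pm\le2e^{-L(M-1)}$. This proves \eqref{fixedz}.

Next, $S(x,M)$ has at most $4M$ boundary points in $\T$. For $x<M$ this holds because it is defined by a trigonometric polynomial of degree less than $2M$. For $x\ge M$, each term on the left of \eqref{sing} has the form $|cb+d|^2$, with $c,d$ polynomials of degree at most $M$ in $z$ or in $1/z$. Their sum is $p+\operatorname{Re}(qb)$, where $p,q$ are trigonometric polynomials of degree at most $M$. Thus $S(x,M)=\{p-2e^{LM}\le|q|\}$. Its boundary points are zeros of $(p-2e^{LM})^2-|q|^2$, and if this function vanishes identically then $S(x,M)=\T$.

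If the two sets meet, then either both equal $\T$ or a boundary point of one lies in the other. They are independent, so the lemma follows from \eqref{fixedz}.
\end{proof}

For $n>a$ the function $z\mapsto T^z_{n,a}(1)$ is a nonconstant finite Blaschke product. Its argument is therefore strictly increasing on $\T$.

\begin{lemma}\label{minami}
Let $a\ge0$, $N\ge1$ and $0<\eta\le1$. The probability that $\arg T^z_{a+N,a}(1)$ increases by more than $4\pi$ on some arc of length $\eta$ is at most $AN^2\eta$.
\end{lemma}

\begin{proof}
Fix an arc of length $s=2\eta$, from $z_0$ to $z_1$, and let $\Delta_n$ be the increase of $\arg T^z_{n,a}(1)$ on it. Then $\Delta_a=0$, and $\Delta_{n+1}$ is the length of the image of an interval of length $\Delta_n+s$ under a lift of $g_{\alpha_n}$ to $\mathbb R$. In particular, for an integer $k$ we have $\Delta_{n+1}\ge2\pi k$ if and only if $\Delta_n+s\ge2\pi k$.

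Condition on $\alpha_a,\dots,\alpha_{m-1}$, where $a\le m<a+N$, and suppose that $0\le\Delta_m+s-2\pi k\le s$. Compare the trajectories that use $z_1$ up to step $l$ and $z_0$ afterwards, for successive values of $l$. This writes $\Delta_{a+N}-2\pi k$ as a sum over $m\le l<a+N$. The $l$th term is the length of the image under $T^{z_0}_{a+N,l+1}\circ g_{\alpha_l}$ of an arc of length at most $s$, determined by $\alpha_a,\dots,\alpha_{l-1}$. For a fixed automorphism $T$ and a fixed $b\in\T$, \eqref{density} gives
\[
\Ex|(T\circ g_{\alpha_l})'(b)|\le A\int|T'|\,d\sigma=A .
\]
By Markov's inequality, the conditional probability of $\Delta_{a+N}\ge2\pi(k+1)$ is thus at most $ANs$.

Apply this first with $m=a$ and $k=0$. Then apply it with $k=1$ at the first $m$ for which $\Delta_m+s\ge2\pi$. We get $\Pb(\Delta_{a+N}\ge4\pi)\le(ANs)^2$. Every arc of length $\eta$ lies in one of $C/\eta$ fixed arcs of length $2\eta$, and the lemma follows.
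\end{proof}

\begin{proof}[Proof of Theorem \ref{ule}]
\emph{Selection of the coefficients.} Put $N=R^5$, $\eta=N^{-10}$ and $d_0=\lceil1/(L\eps)\rceil$. For $d=y-x\ge d_0$ let $B_{x,y}$ be the event of Lemma \ref{twobox} with $M=\lfloor d/2\rfloor$. Let $B_a$ be the event of Lemma \ref{minami}. For large $C_0$ and small $\eps$,
\[
\Pb(B_{x,y})\le e^{-Ld/5},\qquad \Pb(B_a)\le N^{-7}.
\]
These events depend on at most $2d$ and $N$ variables, respectively.

The local lemma \cite[Lemma 5.1.1]{AS} says that finitely many events can all be avoided if they have weights $\xi_B\in(0,1)$ with $\Pb(B)\le\xi_B\prod(1-\xi_{B'})$. Here the product runs over the other events that share a variable with $B$. Give $B_{x,y}$ the weight $e^{-Ld/10}$ and $B_a$ the weight $N^{-3}$. The events involving any one variable have total weight at most
\[
\sum_{d\ge d_0}2de^{-Ld/10}+N^{-2}\le Ae^{-1/(20\eps)}+N^{-2}\le2N^{-2}.
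\]
So for an event depending on $u$ variables the product is at least $e^{-4u/N^2}$, and the hypothesis holds once $8/N^2\le L/10$.

In view of \eqref{deriv}, avoiding $B_{x,y}$ and $B_a$ implies, respectively, the following closed conditions on the coefficients. We set $\varphi_n=0$ for $n<0$.
\begin{enumerate}
\item[a)] For every $z\in\T$, at least one $v\in\{x,y\}$ satisfies
\begin{equation}\label{regular}
2e^{LM}|\varphi_v(z)|^2\le|\varphi_{v-M}(z)|^2+|\varphi_{v+M}(z)|^2 .
\end{equation}
\item[b)] $\arg T^z_{a+N,a}(1)$ increases by at most $4\pi$ on every arc of length $\eta$.
\end{enumerate}
The product of the closed disks is compact. Hence one sequence $\{\alpha_n\}$ satisfies a) whenever $|x-y|\ge d_0$, and b) for all $a$. Let $\mu$ be its measure.

\emph{Proof of \eqref{L}.} The series $\sum(n+1)^{-2}|\varphi_n|^2$ is $\mu$-integrable, so $\varphi_n(z)=O(n)$ for $\mu$-almost every $z$. Fix such a $z$ and take $x=0$. For large $y$, \eqref{regular} fails at $v=0$. So it holds at $v=y$, which gives $\varphi_y(z)\to0$. Thus $|\varphi_n(z)|$ attains its maximum at some $n=x(z)$. At $v=x(z)$ the inequality \eqref{regular} always fails, and a) gives
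\[
|\varphi_n(z)|^2\le f(|n-x(z)|)\,|\varphi_{x(z)}(z)|^2,\qquad f(u)=\min\{1,e^{-L(u-d_0)/2}\}.
\]
Note that $\sum_{u\ge0}(u+1)f(u)\le A$. It follows that $z$ is a mass point, so $\mu$ is pure point.

The numbers $p(n,z)=\mu(\{z\})|\varphi_n(z)|^2$ sum to $1$ both in $n$ and in $z$. Also $p(n,z)\le f(|n-x(z)|)$ and $p(x(z),z)\ge1/A$. So at most $A$ mass points share a value of $x(z)$. Moreover,
\[
\#\{z:x(z)<n\}-n=\sum_{x(z)<n}\ \sum_{m\ge n}p(m,z)-\sum_{x(z)\ge n}\ \sum_{m<n}p(m,z),
\]
and both double sums are at most $A$. Enumerate the mass points $\lambda_j$ so that $x(\lambda_j)$ is nondecreasing. Then $|x(\lambda_j)-j|\le A$, which proves \eqref{L} for large $C_0$.

\emph{Proof of \eqref{S}.} Suppose that \eqref{S} fails for $j,k$. Put $a=\max\{0,j-\lfloor N/2\rfloor\}$ and let $U$ be the unitary block described before \eqref{para}, with any $\tau\in\T$. The modified coefficients are at distance at least $N/3$ from $j$ and $k$. Restrict the normalized eigenvectors for $\lambda_j$ and $\lambda_k$ to the block. By \eqref{L}, they remain orthonormal eigenvectors up to errors $O(e^{-R})$. Thus $\|(U-\lambda_j)v\|\le2R^{-51}\|v\|$ on a two-dimensional space, and \eqref{para} has two solutions within $2R^{-51}$ of $\lambda_j$.

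Since $\tau$ is arbitrary, $T^z_{a+N,a}(1)$ takes every unimodular value twice on an arc shorter than $\eta=R^{-50}$. This contradicts b).
\end{proof}

\section{Moving the mass points}\label{moving}

We now move all the mass points and compensate by an explicit change of the weights. Given distinct points $\lambda_j'\in\T$, put
\begin{equation}\label{weights}
r_{jk}=\frac{\lambda_j'-\lambda_k'}{\lambda_j-\lambda_k},\qquad w_j'=w_j\prod_{k<j}|r_{jk}|^{-2}.
\end{equation}

\begin{theo}\label{stable}
Let $R$ be a sufficiently large integer and let $\mu$ satisfy \eqref{L}. Suppose that
\begin{enumerate}
\item[(i)] $\big|\prod_{j<n}(\lambda_j'/\lambda_j)-1\big|\le R^{-20}$ for all $n$;
\item[(ii)] $|r_{jk}-1|\le R^{-20}$ for $0<|j-k|\le R^4$;
\item[(iii)] $\sum_{k:\,0<|k-j|\le M}\log^+(1/|r_{jk}|)\le M/R^2$ for all $j$ and $M$.
\end{enumerate}
Then $\sum w_j'<\infty$, and the probability measure $\mu'$ proportional to $\sum w_j'\delta_{\lambda_j'}$ satisfies $|\alpha_n(\mu')-\alpha_n(\mu)|\le1/R$ for all $n$.
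\end{theo}

\begin{proof}
By (iii) and \eqref{L} with $n=0$, we have $w_j'\le e^{R-j/R+2j/R^2}$, which is summable.

Fix $n\ge1$ and let $I$ be the random set of Section \ref{prelim} for $\mu$. By \eqref{weights}, the corresponding law for $\mu'$ has density $W/\Ex W$ with respect to the law of $I$, where
\[
W=\prod_{k<j,\ j\in I,\ k\notin I}|r_{jk}|^{-2}.
\]
Put $\Theta=\prod_{j\in I}\lambda_j'/\lambda_j$. By \eqref{heine} it suffices to prove that
\begin{equation}\label{goal}
\Ex|W-1|+\Ex|W\Theta-1|=O(R^{-12})
\end{equation}
uniformly in $n$.

Let $D=I\triangle\{0,\dots,n-1\}$ and $d(m)=|m-n+\frac12|$. Call an index $m$ \emph{far} if $d(m)>R^4/2$, and let $D_*$ be the set of far indices in $D$. Assign each pair $(k,j)$ occurring in $W$ to a member $m$ of the pair for which $d(m)$ is largest. If $m=j$ then $j\ge n$, and if $m=k$ then $k<n$. In both cases $m\in D$ and $j-k\le2d(m)$.

At most $R^8$ pairs are assigned to indices that are not far. By (ii) they contribute a factor $1+O(R^{-12})$. Applying (iii) to the other pairs, we get
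\[
W\le2\prod_{m\in D_*}e^{4d(m)/R^2}.
\]
If $D_*=\emptyset$, then $W=1+O(R^{-12})$. In that case also $\Theta=1+O(R^{-16})$, by (i) and because $\#D\le R^4+1$.

It remains to treat $D_*\neq\emptyset$. The probability $q_m=\Pb(m\in D)$ equals $Q_{mm}$ for $m\ge n$ and $1-Q_{mm}$ for $m<n$. By \eqref{L}, $q_m\le2Re^{R-d(m)/R}$. For a finite set $Y$, apply the two inequalities \eqref{hadamard} to $Y\cap[n,\infty)$ and $Y\cap[0,n)$, and take the geometric mean. This gives $\Pb(Y\subseteq D)\le\prod_{m\in Y}\sqrt{q_m}$. Summing over the possible values $Y$ of $D_*$, we obtain
\[
\Ex\big[(1+W)\mathbf 1_{D_*\neq\emptyset}\big]\le3\Big(\prod_{m\text{ far}}\big(1+\sqrt{q_m}\,e^{4d(m)/R^2}\big)-1\Big)\le e^{-R}
\]
for large $R$. This proves \eqref{goal}.
\end{proof}

\section{Measures supported on a prescribed set}\label{placing}

The new mass points must lie in $E$ and must not come too close to each other too soon. We choose them by golden ratio rotation, a device also used in scheduling \cite{IR}.

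Let $\omega=(\sqrt5-1)/2$. With $\kappa$ as in Theorem \ref{moduli},
\begin{equation}\label{dioph}
\operatorname{dist}(m\omega,\mathbb Z)\ge1/(\kappa m),\qquad m\ge1 .
\end{equation}
For $m=1$ this is an equality. For $m\ge2$ and $p$ the integer nearest to $m\omega$, it follows from $1\le|p^2+pm-m^2|\le|p-m\omega|(\sqrt5\,m+\frac12)$.

Let $\nu$ be a probability measure on $\T$ without atoms. Its distribution function defines a continuous map $F:\T\to\mathbb R/\mathbb Z$, which is onto even when restricted to $\supp\nu$. It sends an arc $J$ to an arc of length $\nu(J)$. A \emph{golden sequence} for $\nu$ is a sequence $z_k\in\supp\nu$ with $F(z_k)=k\omega$, $k\ge0$. Its terms are distinct.

\begin{lemma}\label{golden}
Let $z,y_1,\dots,y_M\in\T$ satisfy $F(y_m)=F(z)\pm m\omega$, with the same sign for all $m$. If $\psi:[0,2]\to[0,\infty]$ is nonincreasing, then
\[
\sum_{m=1}^M\psi(|z-y_m|)\le\kappa M\int\psi(|z-\zeta|)\,d\nu(\zeta).
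\]
\end{lemma}

\begin{proof}
By \eqref{dioph}, the points $F(z),F(y_1),\dots,F(y_M)$ are at least $1/(\kappa M)$ apart. So an arc $J$ containing $z$ contains at most $\kappa M\nu(J)$ of the $y_m$. Apply this to $J=\{\zeta:\psi(|z-\zeta|)>t\}$ and integrate over $t>0$.
\end{proof}

From now on $\cp E>0$, $\ell=\log(1/\cp E)$, and $\nu$ is the equilibrium measure of $E$. It has no atoms, and Frostman's theorem \cite{Ransford} states that
\begin{equation}\label{frostman}
V(z):=\int\log\frac1{|z-\zeta|}\,d\nu(\zeta)\le\ell\quad\text{for all }z .
\end{equation}

\begin{lemma}\label{thick}
Let $s>0$ be sufficiently small and $0<\ell\le s^3$. Then $\nu(J)\ge s/30$ for every arc $J$ of length $s/3$, and
\[
\int\log^+\frac s{|z-\zeta|}\,d\nu(\zeta)\le Cs,\qquad z\in\T .
\]
\end{lemma}

\begin{proof}
The function $\ell-V$ is nonnegative on $\T$ and has mean $\ell$. So its Fourier coefficients are at most $\ell$ in modulus, which means that $|\hat\nu(k)|\le2k\ell$ for $k\ge1$. The Erd\H{o}s--Tur\'an inequality
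\[
\sup_{J\text{ arc}}|\nu(J)-\sigma(J)|\le C\Big(\frac1K+\sum_{k=1}^K\frac{|\hat\nu(k)|}k\Big),
\]
with $K=\lceil\ell^{-1/2}\rceil$, bounds the left side by $C\sqrt\ell$. This gives the first claim.

For the second, write
\[
\log^+\frac s{|z-\zeta|}=\log\frac1{|z-\zeta|}+\log\max\{s,|z-\zeta|\}
\]
and integrate against $\nu-\sigma$. The first term on the right gives at most $\ell$. The second has total variation $2\log(2/s)$, so it gives at most $C\sqrt\ell\log(2/s)\le s$. The integral of the left side against $\sigma$ is at most $Cs$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\mathcal D(E)\le2$ and $\mathcal D(\T)=0$, we may assume that $\ell$ is positive and small. Define $\eps$ by $\ell=(2\eps^{-C_0})^{-240}$, so that $\ell\le R^{-240}$. Given $\mu_0$, apply Theorem \ref{ule} with $\beta_n=\alpha_n(\mu_0)$. We shall find points $\lambda_j'\in E$ that satisfy (i)--(iii). Theorem \ref{stable} then gives a measure $\mu'$ supported on $E$ with
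\[
|\alpha_n(\mu')-\alpha_n(\mu_0)|\le3\eps+1/R\le4\eps\le C(1-\cp E)^{1/(240C_0)},
\]
as required.

Divide $\T$ into $R^{80}$ equal arcs, called cells, of length $s=2\pi R^{-80}$. For each cell $J$ let $\nu_J$ be the normalized restriction of $\nu$ to its middle third, and fix a golden sequence for $\nu_J$. Put $\psi(u)=\log(1+4s/u)$. Since $\psi(u)\le\log5+\log^+(s/u)$, Lemma \ref{thick} gives
\begin{equation}\label{cellpot}
\int\psi(|z-\zeta|)\,d\nu_J(\zeta)\le C,\qquad z\in\T .
\end{equation}

Treat the indices $j=0,1,2,\dots$ in turn. Send $\lambda_j$ to one of the two cells adjacent to its own, and let $\lambda_j'$ be the first unused term of the golden sequence of that cell. The angular displacement is at most $2s$. Choose its sign opposite to that of the sum of the earlier displacements. Then all these sums lie in $[-2s,2s]$, which gives (i). Condition (ii) follows from \eqref{S}, because $4sR^{51}\le R^{-20}$.

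For (iii), fix $j$ and $M$, and note that $\log^+(1/|r_{jk}|)\le\psi(|\lambda_j'-\lambda_k'|)$. Call $k$ \emph{close} if $|\lambda_j'-\lambda_k'|<R^{-52}$. An index that is not close contributes at most $4sR^{52}\le R^{-20}$. By \eqref{S}, any two close indices, including $j$ itself, differ by more than $R^4$. So the sum in (iii) contains at most $M/R^4$ close indices on each side of $j$.

If $\lambda_k'$ and $\lambda_j'$ lie in different cells, then $|\lambda_j'-\lambda_k'|\ge s/2$ and the contribution is at most $\log9$. The indices sent to the same cell as $j$ are all close, and they receive consecutive terms of one golden sequence. By Lemma \ref{golden} and \eqref{cellpot} they contribute at most $CM/R^4$ in total. The whole sum is therefore at most $CM/R^4\le M/R^2$.
\end{proof}

\section{Further results for sets of small capacity}\label{small}

For Theorem \ref{moduli} we choose weights that make the Newton polynomials at suitable nodes almost orthogonal. The nodes play a role similar to that of Leja points in stable Newton interpolation \cite{Reichel}.

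\begin{lemma}\label{nodes}
There is a sequence $\{\lambda_k\}_{k\ge0}\subset E$, dense in $E$, such that
\[
\prod_{m=1}^M|\lambda_k-\lambda_{k-m}|\ge\Big(\frac3{10}(\cp E)^\kappa\Big)^M,\qquad 1\le M\le k .
\]
\end{lemma}

\begin{proof}
Put $\Sigma(k,M)=\sum_{m=1}^M\log(2/|\lambda_k-\lambda_{k-m}|)$ and $B=\kappa(\ell+\log2)$. Since $2^{1-\kappa}e^{-1/20}>3/10$, it suffices to achieve $\Sigma(k,M)\le(B+\frac1{20})M$.

Start from a golden sequence for $\nu$. By Lemma \ref{golden} and \eqref{frostman}, $\Sigma(k,M)\le BM$. By equidistribution of $k\omega$, any $M$ consecutive terms put $M\nu(J)+o(M)$ points in an arc $J$, uniformly in the arc and in the starting index. In particular, the sequence is dense in $\supp\nu$.

Let $\zeta_1,\zeta_2,\dots$ be distinct points dense in $E\setminus\supp\nu$. The list may be finite or empty. We insert them one at a time, and show that inserting $\zeta=\zeta_i$ raises the constant in the bound by at most $\eta=2^{-i}/20$. Let $d>0$ be the distance from $\zeta$ to $\supp\nu\cup\{\zeta_1,\dots,\zeta_{i-1}\}$. Replace $\lambda_K$ by $\zeta$, where $K=K_i$ is to be chosen.

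For $k\ne K$ the sum $\Sigma(k,M)$ grows by at most $\log(2/d)$. For $k=K$, equidistribution gives $\Sigma(K,M)/M\to V(\zeta)+\log2\le B$ as $M\to\infty$, uniformly in $K\ge M$. So the required bound holds for $M\ge M_0$, with $M_0$ independent of $K$.

For $M<M_0$, the affected sums involve only $\lambda_{K-M_0},\dots,\lambda_{K+M_0}$. Let $K\to\infty$ in such a way that $K\omega\to F(\zeta)$ and these points converge. The limits are distinct and have $F$-values $F(\zeta)+m\omega$, $|m|\le M_0$. Lemma \ref{golden} applies to them. Hence the affected sums are at most $(B+\eta)M$ for some arbitrarily large $K$.

Take $K_{i+1}>2K_i$. Every sum eventually stabilizes, so the final sequence satisfies the bound. The replaced indices have density zero, so the sequence is dense in $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moduli}]
Take the nodes of Lemma \ref{nodes} and put $N_k(z)=\prod_{m<k}(z-\lambda_m)$. For a sequence $t=\{t_k\}_{k\ge0}$ in $[\frac12,2]$ define
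\[
h_k=t_k\varrho_0\cdots\varrho_{k-1},\qquad \mu_t=\sum_{k\ge0}\frac{h_k^2}{|N_k(\lambda_k)|^2}\,\delta_{\lambda_k}.
\]
The $k$th weight is positive and at most $4\cdot81^{-k}$. So $\mu_t$ is finite, its support is $E$, and its moments are continuous in $t$ for the product topology.

A polynomial $\sum c_kN_k/h_k$ has norm $\|Xc\|_{\ell^2}$ in $L^2(\mu_t)$, where $X$ is lower triangular with unit diagonal and
\[
X_{jk}=\frac{h_j}{h_k}\prod_{m=k}^{j-1}\frac1{\lambda_j-\lambda_m},\qquad |X_{jk}|\le4\cdot9^{-(j-k)},\qquad j>k .
\]
Hence $X$ is within $1/2$ of the identity in norm. A monic polynomial of degree $n$ has $c_n=h_n$, so the extremal property of $\Phi_n$ gives $h_n/2\le\|\Phi_n\|_{\mu_t}\le3h_n/2$.

Thus $t\mapsto\{h_n/\|\Phi_n\|_{\mu_t}\}_{n\ge0}$ is a continuous map of the compact convex set $[\frac12,2]^{\mathbb N_0}$ into itself. By the Schauder--Tychonoff theorem it has a fixed point. There $\|\Phi_n\|=\varrho_0\cdots\varrho_{n-1}$ for all $n\ge0$. So $\mu_t$ is a probability measure and $\rho_n=\varrho_n$.
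\end{proof}

\section{Examples}\label{examples}

\noindent{\bf Example 1} (gaps of small total length). Let $U\subset\T$ be open with $\sigma(U)\le1/2$, and let $E=\T\setminus U$. By Parseval's identity, the normalized arc length $\nu_0$ on $E$ has logarithmic energy
\[
\sum_{k\ge1}\frac{|\hat\nu_0(k)|^2}k\le\frac12\Big(\frac1{\sigma(E)}-1\Big)\le\sigma(U).
\]
Hence $\mathcal D(E)\le C\sigma(U)^\gamma$. Any family of arcs of small total length can thus be cleared from the support of any measure, at a cost independent of the number and the position of the arcs.

\medskip

\noindent{\bf Example 2} (thin sets). For an infinite closed $K\subseteq\T$, the set $E_p=\{z:z^p\in K\}$ has capacity $(\cp K)^{1/p}$. Fix $K$ of positive capacity and Hausdorff dimension zero. Then each $E_p$ has dimension zero, and yet $\mathcal D(E_p)=O(p^{-\gamma})$.

In contrast, let $E_p'$ consist of the $p$ closed arcs of length $e^{-p}$ centered at the $p$th roots of unity. These sets also tend to $\T$ in the Hausdorff metric. However, $\cp E_p'\to1/e$, so $\mathcal D(E_p')$ stays away from $0$.

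\medskip

\noindent{\bf Example 3} (the exponent in Theorem \ref{moduli}). Fix distinct points $\zeta_1,\dots,\zeta_d\in\T$, and put $p_i=2^{i-1}$ and $s=\sum1/p_i=2-2^{1-d}$. For small $\eps$ let $E_\eps$ be the union of the closed arcs $J_i$ with centers $\zeta_i$ and lengths $\eps^{p_i}$. The measure that spreads mass $1/(sp_i)$ uniformly on each $J_i$ has energy $s^{-1}\log(1/\eps)+O(1)$. So $\eps=O((\cp E_\eps)^s)$. We claim that
\begin{equation}\label{pin}
\inf_n\rho_n(\mu)=O(\eps)
\end{equation}
uniformly over nontrivial measures supported on $E_\eps$. Since $d$ is arbitrary, Theorem \ref{moduli} then fails for every exponent below $2$, whatever the constant.

Suppose instead that $\inf_n\rho_n/\eps\to\infty$ along a sequence of such measures, with $\eps\to0$. Let $H$ be the matrix of multiplication by $z$ in the basis $\{\varphi_n\}$. It is upper Hessenberg with $H_{n+1,n}=\rho_n$, and it is unitary because $E_\eps\ne\T$. Pass to a subsequence along which all entries converge.

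Cut the nonnegative integers between $n$ and $n+1$ whenever $\rho_n\to0$. With $q(z)=\prod(z-\zeta_i)$ we have $\rho_n\cdots\rho_{n+d-1}\le\max_{E_\eps}|q|\to0$, so the resulting blocks are finite. By unitarity, both off-diagonal corners of $H$ at a cut have Hilbert--Schmidt norm $\rho_n$.

Let $Y=[u,v]$ be a union of consecutive blocks. The compression $H_Y$ then tends to a unitary matrix $H_Y^0$, which is a direct sum over the blocks and satisfies $q(H_Y^0)=0$. The compression $G_Y$ of $G(z)=(z-H)^{-1}$ tends to $(z-H_Y^0)^{-1}$, locally uniformly off the points $\zeta_i$. On a single block the limit has nonzero subdiagonal entries, so its eigenvalues are simple. Label the sites of each block, one to one, by the indices $i$ of its eigenvalues $\zeta_i$.

We use the identity
\[
G_{vu}(z)=\rho_u\cdots\rho_{v-1}\det G_Y(z).
\]
For finite Hessenberg matrices it follows from Cramer's rule and Jacobi's complementary minor formula. It extends to $H$ by truncation for $|z|>1$, and then by analytic continuation.

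Suppose that two sites $n<n'$ have the label $i$ and $n'-n\le p_i$. Let $Y$ be the smallest union of consecutive blocks containing both. Then $\rho_u\cdots\rho_{v-1}/\eps^{p_i}\to\infty$, because the factors $\rho_m$ with $m<n$ or $m\ge n'$ have positive limits. The point $\zeta_i$ is an eigenvalue of $H_Y^0$ of some multiplicity $k\ge2$. Multiply the identity by $(z-\zeta_i)^{k-1}$ and integrate over a small fixed circle around $\zeta_i$. The left side has modulus
\[
2\pi\Big|\int_{J_i}(\zeta-\zeta_i)^{k-1}\varphi_u\overline{\varphi_v}\,d\mu\Big|\le2\pi\eps^{p_i}.
\]
The integral of $(z-\zeta_i)^{k-1}\det G_Y$ has a nonzero limit, which is a contradiction. So two sites with label $i$ are always more than $2^{i-1}$ apart.

No such labelling exists. This is a known example in pinwheel covering \cite{KK,KS}, and we recall the argument. We show by induction that any $2^j$ consecutive sites carry a label greater than $j$. This is clear for $j=0$. If $2^j$ consecutive sites had labels at most $j$, their first half would contain a label $j$. So would the $2^{j-1}$ sites following that label, which is impossible. The case $j=d$ gives a contradiction and proves \eqref{pin}.

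\end{document}
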